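# Unitarity of Arthur packets of unipotent representations of p-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Arthur's unitarity conjecture for the microlocal packets of unipotent representations of reductive $p$-adic groups that split over an unramified extension. This includes the exceptional groups and has no restriction on $p$. The proof is local and uses no case analysis. We construct a Hodge filtration on irreducible modules of Lusztig's graded Hecke algebras and show that it decides unitarity, a $p$-adic analogue of the Schmid–Vilonen conjecture. We then verify this criterion for Arthur packets, using an $SU(2)$-invariant function on a Slodowy variety built from Nahm's equations.

## 1. Introduction

Moussaoui [Mo] matched the Bernstein decomposition of a split classical group with the decomposition of enhanced Langlands parameters by cuspidal support. The geometry of parameters is now known to govern Hecke algebras and character formulas in wide generality [AMS, So1]. We show that it also governs unitarity.

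Let $\mathbf G$ be a connected reductive group over a $p$-adic field $F$, and let $\psi:W_F\times SL_2\times SL_2\to{}^L\mathbf G$ be an Arthur parameter. Its Langlands parameter defines an orbit $C_\psi$ in the Vogan variety $V$ of its infinitesimal parameter. Under the local Langlands correspondence, each irreducible $\pi$ with this infinitesimal parameter gives an intersection complex $IC(\pi)$ on $V$. Following [ABV, Vo, CFMMX], the Arthur packet is
$$\Pi_\psi=\{\pi:\ \overline{T^*_{C_\psi}V}\text{ occurs in the characteristic cycle of }IC(\pi)\}.$$
Arthur conjectured that his packets consist of unitary representations [Ar1].

### Previous results

* For real groups, the conjecture was proved in 2026 [U].
* For $p$-adic classical groups, the endoscopic packets are unitary by global methods [Ar2]. They are identified with $\Pi_\psi$ in [CHLLRX], under a twisted Kazhdan–Lusztig hypothesis, and in [CO] for unipotent representations of $SO_{2n+1}$ with $p$ large.
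* For unipotent representations of general groups, unitarity is known when one of the two $SL_2$ factors acts trivially. This covers tempered representations and their Aubert duals [BM1, BM2, BC1].
* In small rank there are explicit classifications of unitary representations, such as [Mu, Ci]. Ciubotaru and Okada [CO] computed the exceptional packets with real infinitesimal character.

To my knowledge, no general unitarity theorem was known when both $SL_2$ factors act nontrivially.

### New results

We use Lusztig's correspondence for unipotent representations [Lu4], extended to non-adjoint groups in [So2].

**Theorem 1.** *Suppose that $\mathbf G$ splits over an unramified extension and that $\psi$ is trivial on inertia. Then every member of $\Pi_\psi$ is unitary.*

This follows from a theorem on graded Hecke algebras. Let $G$ be a connected complex semisimple group. Let $\mathbb H$ be the graded Hecke algebra of any cuspidal local system on a Levi subgroup of $G$, and let $W$ be its Weyl group. For semisimple $\sigma\in\mathfrak g$, write $\mathfrak g_j$ for the eigenspaces of $\operatorname{ad}\sigma$, and put $G_0=Z_G(\sigma)$. The irreducible modules $L_b$ with central character $\sigma$ are indexed by certain simple $G_0$-equivariant perverse sheaves $IC_b$ on $V=\mathfrak g_2$.

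**Theorem 2.** *Let $(e,h,f)$ and $(e',h',f')$ be commuting $\mathfrak{sl}_2$-triples in $\mathfrak g$, possibly zero, and let $\sigma=h+h'$. If the conormal bundle of $G_0e$ occurs in the characteristic cycle of $IC_b$, then $L_b$ is unitary.*

The main tool is a criterion for all irreducible modules with rational central character, meaning that $\operatorname{ad}\sigma$ has rational eigenvalues. Section 2 defines the star operation $\bullet$, the involution $\theta$ of $\mathbb H$, and a canonical $W$-stable *Hodge filtration* $\mathcal F_0\subset\mathcal F_1\subset\cdots$ on such a module.

**Theorem 3.** *Let $L$ be an irreducible $\mathbb H$-module with rational central character.*

*(a) $L$ has a $\bullet$-invariant Hermitian form that is nondegenerate on every $\mathcal F_p$ and definite of sign $(-1)^p$ on $\mathcal F_p\cap\mathcal F_{p-1}^\perp$.*

*(b) $L$ is unitary if and only if it has a linear operator $\theta_L$ that satisfies $\theta_L y=\theta(y)\theta_L$ for $y\in\mathbb H$, preserves $\mathcal F$, and acts on $\operatorname{gr}_pL$ by $(-1)^p$.*

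*In particular, if $-1\in W$, then $L$ is unitary if and only if this element acts on $\operatorname{gr}_pL$ by $\epsilon(-1)^p$, with $\epsilon$ independent of $p$.*

For arbitrary groups and ramified $\psi$, we prove unitarity of the corresponding Hecke algebra modules (Corollary 13). We do not claim its transfer to the $p$-adic group in that generality.

### Sources of the ideas

Theorem 3 is modelled on the Schmid–Vilonen programme for real groups [SV, DV]. The operation $\bullet$ comes from [BC2]. Passing to a projective quotient to get local Hodge–Riemann relations is in the spirit of [Wi]. For recent related work on Jantzen filtrations, see [Dr], which uses hyperbolic restriction, and [J]. The $SU(2)$-action on nilpotent orbits is Kronheimer's [Kr], and Lemma 9 adapts a convexity argument of Donaldson [Do].

Sheaves have complex coefficients, and equivariant derived categories are those of [BL].

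## 2. The Hodge filtration

### 2.1. The algebra

Let $MU$ be a parabolic subgroup of $G$ and let $\mathcal E$ be a cuspidal local system on a nilpotent $M$-orbit $\mathcal C$. Put $\mathfrak t=\operatorname{Lie}Z(M)$ and $W=N_G(M)/M$. Let $\mathcal N$ be the nilpotent cone. The group $G\times\mathbb C^\times$ acts on $\mathfrak g$ by $(g,z)x=z^{-2}\operatorname{Ad}(g)x$. Consider
$$\mu:\dot{\mathcal N}=G\times^{MU}(\mathcal C+\mathfrak u)\to\mathfrak g,\qquad K=\mu_!\dot{\mathcal E}[\dim\dot{\mathcal N}]=\mu_*\dot{\mathcal E}[\dim\dot{\mathcal N}].$$
Then $K$ is a semisimple perverse sheaf supported on $\mathcal N$ [Lu1].

By [Lu2] (see [So1, §1]), the graded algebra $\mathbf H=\operatorname{Ext}^*_{G\times\mathbb C^\times}(K,K)$ is $\mathbb C[W]\otimes S(\mathfrak t^*)\otimes\mathbb C[\mathbf r]$. Here $\mathbf r$ is central, $\mathfrak t^*$ and $\mathbf r$ have degree 2, and for simple roots $\alpha$,
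$$s_\alpha\omega-s_\alpha(\omega)s_\alpha=c_\alpha\mathbf r\,\omega(\alpha^\vee),\qquad c_\alpha\in\mathbb Z_{>0}.\tag{1}$$
Characters of $M$ span $\mathfrak t^*_{\mathbb R}$ and act through Chern classes on $\dot{\mathcal N}$. We put $\mathbb H=\mathbf H/(\mathbf r-1)$.

The standard elements $\tilde\omega=\omega-\frac{\mathbf r}2\sum_{\alpha>0}c_\alpha\omega(\alpha^\vee)s_\alpha$ satisfy
$$w\tilde\omega w^{-1}=\widetilde{w\omega},\qquad[\tilde\omega_1,\tilde\omega_2]\in\mathbf r^2\mathbb C[W].\tag{2}$$
Let $\theta$ be the automorphism of $\mathbb H$ that fixes $W$ and negates every $\tilde\omega$. Let $\bullet$ be the conjugate-linear anti-involution that inverts elements of $W$ and fixes $\mathbf r$ and $\mathfrak t^*_{\mathbb R}$. These commute, and $*=\bullet\theta$ is the star operation of Barbasch–Moy [BM2, BC2]. A module is *unitary* if it has a positive definite $*$-invariant form.

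### 2.2. Irreducible modules

Fix a rational $\sigma$ and an integer $d>0$ such that $d\sigma$ is a cocharacter. Let $A=\mathbb C^\times$ act through $z\mapsto(z^{d\sigma},z^d)\in G\times\mathbb C^\times$. Its weight on $\mathfrak g_j$ is $d(j-2)$, so $\mathfrak g^A=V$. We have $H_A^*(\mathrm{pt})=\mathbb C[\mathbf r]$.

The simple equivariant perverse sheaves $IC_b$ on $V$ are indexed by classes of pairs $b=(x,\rho)$, where $x\in V$ and $\rho\in\operatorname{Irr}\pi_0Z_{G_0}(x)$. The standard module is
$$E_b=\operatorname{Hom}\bigl(\rho,\,H_A^*(i_x^!K)/(\mathbf r-1)\bigr).$$
Call $b$ *relevant* if $E_b\neq0$. We use the following results of Lusztig [Lu2]; see also [So1, Theorems C and D].

A nonzero $E_b$ has a unique irreducible quotient $L_b$. This parametrizes the irreducible modules by conjugacy classes of relevant pairs $(\sigma,b)$. For relevant $b,b'$,
$$[E_b:L_{b'}]=\sum_k\dim\operatorname{Hom}\bigl(\rho,H^k(i_x^!IC_{b'})\bigr).\tag{3}$$
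The usual formulation with stalks is equivalent, by Verdier duality and complex conjugation.

### 2.3. Hyperbolic restriction

Let $i:\mathfrak g_{\ge2}\to\mathfrak g$ be the inclusion and $\mathrm{pr}:\mathfrak g_{\ge2}\to V$ the projection. Put $K^{\rm hyp}=\mathrm{pr}_*i^!K$.

Hyperbolic restriction preserves purity [Br]. Applying this on approximations to the Borel construction gives a $G_0\times A$-equivariant decomposition
$$K^{\rm hyp}\cong\bigoplus_bN_b\otimes IC_b,$$
where the $N_b$ are graded vector spaces. Since $A$ acts trivially on $V$,
$$\operatorname{Ext}_A^*(K^{\rm hyp},K^{\rm hyp})=\bigoplus_{b,b',k}\operatorname{Hom}(N_b,N_{b'})\otimes\operatorname{Ext}^k(IC_b,IC_{b'})\otimes\mathbb C[\mathbf r].$$
The terms with $k>0$ form a nilpotent ideal, with quotient $\prod_b\operatorname{End}(N_b)[\mathbf r]$. Hence
$$\Lambda_b=N_b\otimes\mathbb C[\mathbf r]$$
is a graded $\mathbf H$-module. Its isomorphism class does not depend on the decomposition.

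For locally closed $Y\subset V$ and closed $Z\subset Y$, we have
$$H^*_{A,Z}(Y,K^{\rm hyp})=\bigoplus_{b,k}H^k_Z(Y,IC_b)\otimes\Lambda_b.\tag{4}$$
The nilpotent ideal raises $k$. So (4) is filtered by $\mathbf H$-submodules according to $k$, and the right side is the associated graded module. If only one $k$ occurs, (4) is an isomorphism of $\mathbf H$-modules.

**Lemma 4.** *The module $\Lambda_b/(\mathbf r-1)$ is $L_b$ if $b$ is relevant, and is zero otherwise.*

*Proof.* Write $L'_b=\Lambda_b/(\mathbf r-1)$. By the localization theorem, $H_A^*(i_x^!K)\to H_A^*(i_x^!K^{\rm hyp})$ is an isomorphism after inverting $\mathbf r$. By (4), $[E_b]=\sum m_{bb'}[L'_{b'}]$ in the Grothendieck group, where $m_{bb'}$ is the right side of (3).

Since $m_{bb}=1$, we get $L'_b=0$ for irrelevant $b$. On relevant indices the matrix $(m_{bb'})$ is unitriangular, so (3) gives $[L'_b]=[L_b]$. ∎

Since $\mathbf H$ is evenly graded and $L_b$ is irreducible, $\Lambda_b$ lives in degrees of one parity. Let $k_b$ be its lowest degree.

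**Definition.** $\mathcal F_pL_b$ is the image of $\Lambda_b^{k_b+2p}$ in $L_b$.

Thus $\operatorname{gr}L_b=N_b$. Concretely, write $K=\bigoplus_{\tau\in\operatorname{Irr}W}\tau\otimes K_\tau$. The multiplicity of $\tau$ in $\operatorname{gr}_pL_b$ is the multiplicity of $IC_b[-k_b-2p]$ in $K_\tau^{\rm hyp}$.

**Example.** Take $G=SL_2$, $K=\mathbb C_{\mathcal N}[2]\oplus\mathbb C_{\{0\}}$ and $\sigma=\nu h$. The hyperbolic restrictions of the two summands lie in degrees $2,0$ if $0\le\nu<1$, and in degrees $0,0$ if $\nu>1$. Theorem 3 therefore recovers the complementary series.

### 2.4. Slices

For $x\in V$, choose a triple $(x,h,f)$ with $h\in\mathfrak g_0$ and $f\in\mathfrak g_{-2}$. Put $S=x+\mathfrak g^f$ and $S_0=S\cap V$. These slices are transverse to the $G$-orbits and the $G_0$-orbits respectively. They are contracted to $x$ by the Kazhdan action $z^2\operatorname{Ad}(z^{-h})$. With origin $x$, the slice $S$ is a linear representation of $A$.

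We use the standard *contraction principle*: an equivariant morphism between representations of $\mathbb C^\times$ with positive weights is an isomorphism if its differential at the origin is.

**Lemma 5.** *Up to a shift, $K^{\rm hyp}|_{S_0}\cong(K|_S)^{\rm hyp}$, compatibly with $\mathbf H$ and with $Z_{G_0}(x,h,f)$.*

*Proof.* Let $\mathfrak c=[f,\mathfrak g]\cap\mathfrak g_{>0}$ and consider
$$\mathfrak c\times(S\cap\mathfrak g_{\ge2})\to S_0+\mathfrak g_{>2},\qquad(\xi,y)\mapsto\exp(\operatorname{ad}\xi)y.$$
This is an $A$-equivariant map over $S_0$, with invertible differential at $(0,x)$. The Kazhdan action times a large power of the $A$-action contracts both sides. So the map is an isomorphism.

By equivariance of $K$, it identifies the $!$-restriction of $K$ to the target with the $!$-pullback of the $!$-restriction of $K$ to $S\cap\mathfrak g_{\ge2}$. Push forward to $S_0$ and use base change. This proves the statement with $!$-restrictions to $S$ and $S_0$. By transversality, these are shifts of the ordinary restrictions. Every step is natural in $K$. ∎

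## 3. Hodge–Riemann relations for hyperbolic restriction

Let $A=\mathbb C^\times$ act linearly on $E=E_-\oplus E_0\oplus E_+$, decomposed by the signs of the weights. Let $P$ underlie an equivariant polarized pure Hodge module on $E$. Put
$$I=H^*_{A,E_+}(E,P).$$
This is a finitely generated graded $\mathbb C[\mathbf r]$-module.

The polarization $P\otimes\overline P\to\omega_E$ and the cup product give a sesquilinear pairing on $I$ with values in $H^*_{A,E_+}(E,\omega_E)=\mathbb C[\mathbf r]\cdot[E_+]$. Setting $\mathbf r=1$ gives a form $B$. Elements whose degrees have different parity are orthogonal. Let $I_{\rm nd}$ be the quotient of $I$ by the span of the homogeneous elements orthogonal to all of $I$.

**Proposition 6.** *The mixed Hodge structure on $I^k$ induces a pure one on $I^k_{\rm nd}$, and $B$ is nondegenerate on $I^k_{\rm nd}$. On the part of type $(p,q)$ of the orthogonal complement of $\mathbf rI_{\rm nd}^{k-2}$ in $I_{\rm nd}^k$, the form $\epsilon(-1)^pB$ is positive definite. The constant $\epsilon\ne0$ depends only on the parity of $k$.*

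*Proof.* Let $n$ be a large even integer. Put $E'=E\oplus\mathbb C^n$, with weight 1 on $\mathbb C^n$, and put $P'=P\boxtimes\mathbb C[n]$. Let $Y$ be the quotient by $A$ of the open set of vectors with nonzero $E'_+$-component.

By geometric invariant theory, $\pi:Y\to E'/\!/A$ is projective, and a real multiple of $\mathbf r$ is relatively ample. The fibre over the origin is the weighted projective space $\mathbb P=\mathbb P(E'_+)$.

The sheaf $P'[-1]$ gives a polarized Hodge module $P_Y$ on $Y$. To construct it, divide by a finite subgroup of $A$ containing all stabilizers, take the invariant direct image, and descend along the remaining principal bundle. Restriction gives $\mathbf r$-linear morphisms of mixed Hodge structures
$$\varrho:I^k\to H_{\mathbb P}^{k-n+1}(Y,P_Y).$$

The adjacent terms in the long exact sequence for removing the origin from $E'_+$ are $H_A^{k-2n}(i_0^!P)$ and $H_A^{k+1-2n}(i_0^!P)$. Hence $\varrho$ is bijective for $k\le n-1$.

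The class $[E'_+]$ restricts to a nonzero multiple of $[\mathbb P]$, and $\int_{\mathbb P}\mathbf r^{\dim\mathbb P}\neq0$. Therefore
$$\int\varrho(a)\cup\overline{\varrho(b)}=c\,B(a,b)\qquad\text{if }\deg a+\deg b=2n-2,\tag{5}$$
where $c\neq0$ depends only on $n$ and the parity of $\deg a$.

Let $Q$ be the quotient of $H^*_{\mathbb P}(Y,P_Y)$ by the radical of this intersection form. By duality, $Q$ is the image of the map from the costalk to the stalk of $\pi_*P_Y$ at the origin. That map vanishes on every simple perverse sheaf not supported at the origin. By the decomposition theorem, $Q^j$ is therefore the summand of ${}^pH^j(\pi_*P_Y)$ supported at the origin.

Saito's direct image theorem [Sa, Théorème 5.3.1] now gives three facts (compare [dCM]):

* each $Q^j$ is pure;
* $\mathbf r^j:Q^{-j}\to Q^j$ is bijective for $j\geq0$;
* on primitive classes of type $(p,q)$ in $Q^{-j}$, the form $\int a\cup\mathbf r^j\bar b$ is $(-1)^p$ times a positive form, up to a constant depending only on the parity of $j$.

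The second fact shows that $I\to Q$ is surjective in all degrees. Take $n-1$ larger than the degrees of the generators of $I$, and let $k\le n-1$. An element of $I^k$ orthogonal to $I^{2n-2-k}$ is then orthogonal to all of $I$. So (5) identifies $Q^{k-n+1}$ with $I^k_{\rm nd}$, and its Lefschetz form with $cB$. The primitive part is the orthogonal complement of $\mathbf rI^{k-2}_{\rm nd}$. This proves the proposition for $k\le n-1$. In higher degrees $\mathbf r:I_{\rm nd}^{k-2}\to I_{\rm nd}^k$ is bijective, so the remaining cases follow. ∎

**Proof of Theorem 3(a).** The local system $\mathcal E$ has finite monodromy. It is thus an orthogonal summand of the complexification of a positive definite rational local system. We apply Hodge theory to the latter and pass to the summand.

The sheaf $K$ is a projective direct image of $IC(\dot{\mathcal E})$ and is perverse. So it inherits a polarization. So does its perverse restriction $P$ to the slice $S$ at $x\in V$. We apply Proposition 6 with $E=S$.

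*The form is $\bullet$-invariant.* The polarization defines an adjoint operation $\dagger$ on $\mathbf H$, which fixes real Chern classes. Applying $\dagger$ to (1) shows that $\delta=s_\alpha^\dagger-s_\alpha\in\mathbb C[W]$ satisfies $\delta\omega=s_\alpha(\omega)\delta$ for all $\omega$. Reducing modulo $\mathbf r$ gives $\delta\in\mathbb Cs_\alpha$. Then $c_\alpha\neq0$ gives $\delta=0$. So $\dagger=\bullet$.

*The algebra $\mathbf H$ preserves $p-q$.* Chern classes have type $(1,1)$. For $W$, consider the summand of $K$ with strict support an orbit closure. Its local system is the top compactly supported cohomology of the fibres of $\mu$ with coefficients in $\dot{\mathcal E}$ [Lu1]. This has a single Hodge type. Hence all endomorphisms of the perverse sheaf $K$ have type $(0,0)$.

*Identification of $I_{\rm nd}$.* Consider the maps
$$H_A^*(i_x^!P)\to I=H_A^*(i_x^!P^{\rm hyp})\to H_A^*(i_x^*P^{\rm hyp})\to H_A^*(i_x^*P).$$
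After inverting $\mathbf r$, the outer maps are isomorphisms and the two end terms are dual. This duality induces $B$, up to a nonzero Euler class. The middle terms are free over $\mathbb C[\mathbf r]$ by Lemma 5. So $I_{\rm nd}$ is the image of the middle map.

Only the sheaves $IC_b|_{S_0}$ supported at $x$ contribute to this image. By (4), up to a shift,
$$I_{\rm nd}\cong\bigoplus_\rho\rho\otimes\Lambda_{(x,\rho)}.$$

The group $Z_{G_0}(x,h,f)$ preserves the form and the Hodge structure. Hence the summands are orthogonal Hodge substructures. On each of them, $B$ is the product of a positive form on $\rho$ and a $\bullet$-invariant form on $\Lambda_{(x,\rho)}$.

Finally, $\rho\otimes L_{(x,\rho)}$ is irreducible under this group and $\mathbb H$ together, so $p-q$ is constant on it. Thus $p$ increases by one when the degree increases by two. Proposition 6 gives the alternating signs after rescaling the form. ∎

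## 4. Nahm's equations

Fix the two triples of Theorem 2, and let $\psi:SL_2\times SL_2\to G$ be the corresponding homomorphism. Choose a maximal compact subgroup $G_c\supset\psi(SU(2)\times SU(2))$. Let $x\mapsto x^*$ be the conjugate-linear map equal to $-1$ on $\operatorname{Lie}G_c$. Put
$$\mathfrak p=\{x:x^*=x\},\qquad\langle x,y\rangle=\operatorname{Re}\operatorname{Kil}(x,y^*).$$
Define $J\in\mathfrak p^3$ by $J_1+iJ_2=e$ and $J_3=h/2$. Define $J'$ in the same way from the second triple.

Let $\mathfrak z$ be the centralizer of $(e,h,f)$, and let $\mathfrak g(j)$ be the eigenspaces of $\operatorname{ad}h$. Put $S=e+\mathfrak g^f$ and $X=S\cap\mathcal N$.

### 4.1. The space of solutions

For $T\in\mathfrak p^3$ put $\Phi(T)=\langle T_1,i[T_2,T_3]\rangle$. Nahm's equations are $\dot T=\nabla\Phi(T)$. With $\alpha=T_3$ and $\beta=T_1+iT_2$, they read
$$\dot\beta=-[\alpha,\beta],\qquad\dot\alpha=-\tfrac12[\beta,\beta^*].\tag{6}$$
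Let $\mathcal M_J$ be the set of solutions on $(0,\infty)$ that tend to $0$ at infinity and for which $u(t)=T(t)-J/t$ is bounded. Give it the topology of the norm $\|u\|=\sup_t|u(t)|$.

**Lemma 7.** *Let $T\in\mathcal M_J$.*

*(a) $|T_1|=|T_2|=|T_3|$, and $|T(t)|\le C/t$ with $C$ depending only on $\mathfrak g$.*

*(b) As $t\to0$, $u(t)=a+O(t^{1/2})$ for some $a\in(\mathfrak p\cap\mathfrak z)^3$. The estimate is uniform when $\|u\|$ is bounded.*

*(c) The sets $\{\|u\|\le R\}$ are compact.*

*Proof.* (a) Each $|T_j|^2$ has derivative $2\Phi$ and tends to $0$, so they are equal. By (6), $\beta(t)$ stays in one adjoint orbit. It tends to $0$, so it is nilpotent. A nonzero nilpotent element is not normal, so compactness gives $|[\beta,\beta^*]|\ge c|\beta|^2$.

Thus $y=|T|^2$ satisfies $\ddot y=6|\dot T|^2\ge c_1y^2$. By convexity $\dot y\le0$ and $\dot y\to0$. Integrating gives $\dot y^2\ge c_2y^3$, and hence $y^{-1/2}\ge c_3t$.

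(b) We have $\dot u=t^{-1}Du+\nabla\Phi(u)$, where $D$ is the Hessian of $\Phi$ at $J$. It equals $\sum_k\operatorname{ad}J_k\otimes\Sigma_k$, where the $\Sigma_k$ are the spin-one matrices. On the spin-$j$ part of $\mathfrak g$, the Clebsch–Gordan rule shows that its eigenvalues lie in $\{j,-1,-j-1\}$. So $\ker D=(\mathfrak p\cap\mathfrak z)^3$, and the positive eigenvalues are at least $1/2$.

The component of eigenvalue $\lambda$ satisfies $(t^{-\lambda}u_\lambda)^{\boldsymbol\cdot}=O(t^{-\lambda})$. Integrate from $0$ if $\lambda\le0$, and from $1$ if $\lambda>0$.

(c) This follows from (a), (b) and the Arzelà–Ascoli theorem. ∎

**Lemma 8.** *For $T\in\mathcal M_J$ there is a unique solution $g_T:(0,\infty)\to G$ of $\dot g=-\alpha g$ such that $g(t)t^{h/2}\to1$ as $t\to0$ and the constant $x(T)=\operatorname{Ad}(g^{-1})\beta$ lies in $S$. Both $x(T)$ and $g_T(1)$ are continuous in $T$. Writing $g_T=\exp(\zeta)t^{-h/2}$ near $0$, we have*
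$$\zeta=O(t|\log t|),\qquad\langle\zeta,h\rangle=o(t),\qquad\operatorname{Kil}(x(T),z)=\operatorname{Kil}(a_1+ia_2,z)\quad(z\in\mathfrak z).\tag{7}$$

*Proof.* The equation for $\zeta$ is
$$\dot\zeta=-\frac1{2t}[h,\zeta]-\frac{\operatorname{ad}\zeta}{\exp(\operatorname{ad}\zeta)-1}\,u_3.\tag{8}$$
Write it as an integral equation on $(0,t_0]$. On the $\lambda$-eigenspace of $-\frac12\operatorname{ad}h$, integrate from $0$ if $\lambda<1$ and from $t_0$ if $\lambda\ge1$. For small $t_0$, uniformly when $\|u\|$ is bounded, this is a contraction in the supremum norm. Its fixed point is $O(t|\log t|)$ and is continuous in $T$.

For this solution, $x=\operatorname{Ad}(g^{-1})\beta$ is constant by (6), and
$$\operatorname{Ad}(t^{-h/2})x=\exp(-\operatorname{ad}\zeta)\beta=e/t+[e,\zeta]/t+a_1+ia_2+o(1).\tag{9}$$
Hence $x\in e+\mathfrak g(\le0)$.

By the contraction principle, conjugation gives isomorphisms
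$$\exp\mathfrak g(\le-2)\times S\cong e+\mathfrak g(\le0),\qquad\exp\mathfrak g(\le-1)\times S\cong e+\mathfrak g(\le1).$$
By the first, we can replace $g$ by $gn$, with $n$ continuous in $T$, so that $x\in S$. Since $t^{-h/2}nt^{h/2}=1+O(t)$, the estimate on $\zeta$ persists. Any two solutions asymptotic to $t^{-h/2}$ differ by an element of $\exp\mathfrak g(\le-1)$, so the second isomorphism gives uniqueness.

Pairing (8) with $h$ gives $\langle\dot\zeta,h\rangle\to-\langle a_3,h\rangle=0$. Pairing (9) with $z$ gives the last formula in (7). ∎

We use the following existence and uniqueness theorem.

**Kronheimer's theorem** [Kr, Theorem 1]. *The map $T\mapsto x(T)$ is a bijection $\mathcal M_J\to X$. The limit of $tT(t)$ as $t\to\infty$ exists and defines an $\mathfrak{sl}_2$-triple, and $x(T)$ lies in the nilpotent orbit of that triple.*

Kronheimer uses the variable $-\frac12\log t$. In this variable $tT$ is a gradient trajectory of the Morse–Bott function $\varphi=\frac12|\cdot|^2+\Phi$, and his boundary conditions are convergence at both ends. They agree with ours. At infinity this follows from Lemma 7(a). At zero it holds because the positive eigenvalues of the Hessian $D+1$ are at least 1, so $tT\to J$ implies $tT-J=O(t)$. His normal form for complex trajectories is the one in Lemma 8.

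By uniqueness in Lemma 8, the scaling $T(t)\mapsto cT(ct)$ corresponds to the Kazhdan action $x\mapsto c\operatorname{Ad}(c^{-h/2})x$. It multiplies $\|u\|$ by $c$. The set $\{\|u\|=1\}$ has compact image not containing $e$, so $\mathcal M_J\to X$ is proper. It is therefore a homeomorphism, and we identify the two spaces.

### 4.2. Rotations

View $T$ as the linear map $\mathfrak{sl}_2\to\mathfrak g$ that sends the standard triple to $(\beta,2\alpha,\beta^*)$. The group
$$\Gamma=G_c\times SU(2)$$
acts on solutions by $T\mapsto\operatorname{Ad}(g)\circ T\circ\operatorname{Ad}(v^{-1})$.

For $J=0$ we have $x(T)=\beta(0)$, and we get a continuous action of $\Gamma$ on $\mathcal N$. It extends the action of $G_c\times S^1$ from §2.1. It preserves every nilpotent orbit, because rotating an $\mathfrak{sl}_2$-triple gives a conjugate triple.

The subgroup
$$\Delta=\{(\psi(v,v),v):v\in SU(2)\}\subset\Gamma$$
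fixes $J$ and $J'$, so it acts on $X$. By uniqueness in Lemma 8, its diagonal torus acts as the circle in $A=\{(z^\sigma,z)\}$, and $g_{zT}=z^\sigma g_Tz^{-\sigma}$.

### 4.3. An invariant function

Define functions on $X$ by
$$\kappa=\int_0^\infty\Bigl(|\alpha|^2-\frac{|h|^2}{4t^2}\Bigr)dt=\frac13\int_0^\infty\Bigl(|T|^2-\frac{|J|^2}{t^2}\Bigr)dt,$$
$$m=\kappa-\langle a_3,J_3'\rangle,\qquad\Psi=\kappa-\langle a,J'\rangle,\qquad\ell(x)=\operatorname{Kil}(x,f').$$
Since $\langle a_3,h\rangle=0$, Lemma 7 shows that the integral converges and that these functions are continuous. The function $\Psi$ is $\Delta$-invariant. By (7),
$$\Psi=m-\operatorname{Re}\ell.\tag{10}$$

The function $\kappa$ has degree one under scaling, and it is positive away from $e$. To see positivity, note that $\varphi(tT)$ increases from $\varphi(J)=|J|^2/6$, and that
$$\frac d{dt}\bigl(t(|tT|^2-|J|^2)\bigr)=6\bigl(\varphi(tT)-\varphi(J)\bigr).$$
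So the integrand of $\kappa$ is nonnegative, and it vanishes identically only for $T=J/t$. By homogeneity there are $c,\delta>0$ such that
$$\kappa(x)\ge c|x-e|^\delta\qquad\text{for }|x-e|\ge1.\tag{11}$$

Consider the flow $x_s=\exp(s-\frac s2\operatorname{ad}\sigma)x$ of $\mathbb R_{>0}\subset A$ on $X$.

**Lemma 9.** *For all $x\in X$ and $s\in\mathbb R$, we have $\kappa(x_s)\ge\kappa(x)+s\,m(x)$.*

*Proof.* Let $T$ correspond to $x$, and use tildes for the data corresponding to $x_s$. Put $\gamma=\tilde g\exp(-s\sigma/2)g^{-1}$. Then
$$\tilde\beta=\exp(s)\operatorname{Ad}(\gamma)\beta,\qquad\tilde\alpha=\operatorname{Ad}(\gamma)\alpha-\dot\gamma\gamma^{-1}.$$
Write $\gamma=k\exp\xi$ with $k(t)\in G_c$ and $\xi(t)\in\mathfrak p$. The operator $\operatorname{ad}\xi$ is self-adjoint. Convexity of the exponential and (6) give
$$|\tilde\beta|^2\ge|\beta|^2+2\langle(s+\operatorname{ad}\xi)\beta,\beta\rangle=(1+2s)|\beta|^2-4\langle\xi,\dot\alpha\rangle.$$

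Taking $\mathfrak p$-components in the formula for $\tilde\alpha$ gives $\operatorname{Ad}(k^{-1})\tilde\alpha=Y(1)$, where
$$Y(\tau)=\cosh(\tau\operatorname{ad}\xi)\alpha-\frac{\sinh(\tau\operatorname{ad}\xi)}{\operatorname{ad}\xi}\dot\xi.$$
Since $Y''=(\operatorname{ad}\xi)^2Y$, the function $|Y|^2$ is convex. Hence $|\tilde\alpha|^2\ge|\alpha|^2-2\langle\dot\xi,\alpha\rangle$.

By Lemma 7(a), $|\beta|^2=2|\alpha|^2$ and $|\tilde\beta|^2=2|\tilde\alpha|^2$. Averaging the two inequalities therefore gives
$$|\tilde\alpha|^2-|\alpha|^2\ge s|\alpha|^2-\frac d{dt}\langle\xi,\alpha\rangle.$$

Integrate over $(\varepsilon,\infty)$. At infinity, $|\alpha|,|\tilde\alpha|\le C/t$ implies $\xi=O(\log t)$, so there is no boundary term there. As $\varepsilon\to0$ we get
$$\kappa(x_s)-\kappa(x)\ge s\kappa(x)+\frac{s|h|^2}{4\varepsilon}+\langle\xi(\varepsilon),\alpha(\varepsilon)\rangle+o(1).\tag{12}$$

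Near zero, $\gamma=\exp(\tilde\zeta)\exp(-s\sigma/2)\exp(-\zeta)$. So $\xi$ is a smooth function of $(\tilde\zeta,\zeta)$, equivariant under $\exp(i\mathbb R\sigma)$. By this equivariance, only the $\mathfrak g_0$-components of $\tilde\zeta$ and $\zeta$ contribute to $\langle\xi,h\rangle$ to first order, and these components commute with $\sigma$. Using (7) and $\langle h,h'\rangle=0$,
$$\langle\xi,h\rangle=-\tfrac s2|h|^2+\langle\tilde\zeta-\zeta,h\rangle+O(t^2\log^2t)=-\tfrac s2|h|^2+o(t).$$
Since $\alpha=h/2t+a_3+o(1)$, it follows that
$$\langle\xi(\varepsilon),\alpha(\varepsilon)\rangle=-\frac{s|h|^2}{4\varepsilon}-s\langle J_3',a_3\rangle+o(1).$$
Substitute this in (12). ∎

Now put
$$\mathcal U=\{\Psi>0\},\qquad Z=\{x\in X\cap\mathfrak g_{\ge2}:\operatorname{Re}\ell(x)\ge0\}.$$
The set $Z$ will compute the Arthur packet. The next proposition replaces its complement by the $\Delta$-stable set $\mathcal U$.

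**Proposition 10.** *We have $\mathcal U\subset X\setminus Z$, and $H^*_{A,Z}(X,K)\cong H^*_{S^1}(X,\mathcal U;K)$ as graded $\mathbf H$-modules.*

*Proof.* By Lemma 9, $m(x_s)$ is a subgradient of $s\mapsto\kappa(x_s)$ at every $s$. It is therefore nondecreasing in $s$, and $m$ vanishes at fixed points of the flow.

If $x\in\mathfrak g_{\ge2}$, then $x_s$ converges to a fixed point as $s\to\infty$, so $m(x_s)$ increases to $0$. Otherwise $|x_s|$ grows exponentially. By (11) so does $\kappa(x_s)$, and hence $m(x_s)\to\infty$.

The function $\ell$ is constant along the flow. By (10), the set $\{s:x_s\in\mathcal U\}$ is empty for $x\in Z$ and is a nonempty open interval for $x\notin Z$.

Let $\Omega=\{(s,x):x_s\in\mathcal U\}$, an open subset of $\mathbb R\times X$. The maps $(s,x)\mapsto x$ and $(s,x)\mapsto x_s$ are topological submersions onto $X\setminus Z$ and $\mathcal U$, with intervals as fibres. Both induce isomorphisms on cohomology with coefficients in $K$ [KS, §3.3]. The two pullbacks of $K$ agree by equivariance.

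The second map has the section $x\mapsto(0,x)$, whose composite with the first is the inclusion $\mathcal U\subset X\setminus Z$. So this inclusion induces an isomorphism on cohomology, and hence on $S^1$-equivariant cohomology. Now apply the five lemma to the two pairs. The resulting isomorphism is natural in $K$, so it is $\mathbf H$-linear. ∎

## 5. Rotations and the Hecke algebra

The sheaf $K$ is $\Gamma$-equivariant. Indeed, $SU(2)$ is simply connected, so the $\Gamma$-action on a nilpotent orbit lifts uniquely to any $G$-equivariant local system. Deligne's construction of intersection complexes can then be carried out $\Gamma$-equivariantly. By uniqueness, the result restricts to the usual $G_c\times S^1$-structure.

Put $\mathbf H'=\operatorname{Ext}^*_\Gamma(K,K)$. Equivariant cohomology is unchanged on passing to a maximal compact subgroup. So the projective bundle formula for $SU(2)/S^1=\mathbb P^1$ gives
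$$\mathbf H=\mathbf H'\oplus\mathbf r\mathbf H',\qquad\mathbf r^2\in\mathbf H'.$$
Let $\iota$ be the automorphism of $\mathbf H$ equal to $1$ on $\mathbf H'$ and $-1$ on $\mathbf r\mathbf H'$.

**Lemma 11.** *The algebra $\mathbf H'$ contains $W$ and all $\tilde\omega$. Consequently $(-1)^{\deg/2}\iota$ fixes $\mathbf r$ and induces $\theta$ on $\mathbb H$.*

*Proof.* For degree reasons $W\subset\mathbf H'$, and there is a unique linear map $c:\mathfrak t^*\to\mathbb C[W]$ with $\tilde\omega+\mathbf rc(\omega)\in\mathbf H'$. By (2), $c$ is $W$-equivariant.

The commutator of two such elements lies in $\mathbf H'\cap\mathbf r\mathbf H=\mathbf r^2\mathbf H'$. Write $c=\sum_wc_w\,w$. Computing the commutator modulo $\mathbf r^2$ with (2) gives
$$c_w(\omega_2)(1-w)\omega_1=c_w(\omega_1)(1-w)\omega_2.$$
Suppose $w\neq1$ and $c_w\neq0$. Then $w$ fixes the hyperplane $\ker c_w$ pointwise, so it is a reflection and $c_w\circ w=-c_w$. But equivariance gives $c_w\circ w=c_w$, a contradiction. Finally, $c_1$ is $W$-invariant, so it vanishes because $G$ is semisimple. ∎

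**Proof of Theorem 3(b).** Let $\langle\ ,\ \rangle_\bullet$ be the form of Theorem 3(a), and put $L_p=\mathcal F_p\cap\mathcal F_{p-1}^\perp$.

Suppose $\theta_L$ exists. The form $\langle\theta_Lv,\theta_Lw\rangle_\bullet$ is $\bullet$-invariant and agrees with $\langle v,w\rangle_\bullet$ on $\mathcal F_0$. By Schur's lemma, $\theta_L$ is an isometry. It therefore preserves $L_p$ and acts on it by $(-1)^p$. So $\langle\theta_Lv,w\rangle_\bullet$ is positive definite. It is $*$-invariant because $*=\bullet\theta$.

Conversely, suppose $L=L_b$ is unitary. Write its positive form as $\langle\theta_Lv,w\rangle_\bullet$. Then $\theta_L$ is self-adjoint and intertwines $\theta$. We first show that it preserves $\mathcal F$.

We may assume $\sigma\in\mathfrak p$. The element $\left(\begin{smallmatrix}0&i\\i&0\end{smallmatrix}\right)\in SU(2)$ acts on $\mathcal N$ by $x\mapsto x^*$ and on $\mathbf H$ by $\iota$. It carries the construction of §2.3 for $\sigma$ to the one for $-\sigma$. So it gives an $\iota$-semilinear graded isomorphism $\Lambda_b\to\Lambda_{b'}$, for some parameter $(-\sigma,b')$. By Lemma 11, the $\theta$-twist of $L_b$ is isomorphic to $L_{b'}$ as a filtered module.

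This twist is also isomorphic to $L_b$. Hence the two parameters are conjugate, and conjugation identifies their Hodge filtrations. By Schur's lemma, $\theta_L$ preserves $\mathcal F$.

Being self-adjoint, $\theta_L$ preserves each $L_p$, where its eigenvalues have sign $(-1)^p$. Its square is a scalar. After a positive rescaling, it acts on $L_p$ by $(-1)^p$.

If $-1\in W$, then $\theta$ is conjugation by this element, by (2). The last assertion follows from Schur's lemma. ∎

## 6. Proof of Theorem 2

Let $\chi_b$ be the multiplicity of the conormal bundle of $G_0e$ in the characteristic cycle of $IC_b$. Put $\mathcal A=H^*_{A,Z}(X,K)$.

**Lemma 12.** *Up to a shift, $\mathcal A\cong\bigoplus_b\Lambda_b^{\oplus\chi_b}$ as graded $\mathbf H$-modules.*

*Proof.* Let $Z_0=\{x\in S_0:\operatorname{Re}\ell(x)\ge0\}$. Since $\ell$ vanishes on $\mathfrak g_{>2}$, Lemma 5 identifies $\mathcal A$ with a shift of $H^*_{A,Z_0}(S_0,K^{\rm hyp})$.

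The conormal space to $G_0e$ at $e$ is $\mathfrak g^e\cap\mathfrak g_{-2}$. The map
$$\operatorname{ad}f':\mathfrak g^e\cap\mathfrak g_0\to\mathfrak g^e\cap\mathfrak g_{-2}$$
is surjective. Indeed, on the part of $\mathfrak g^e$ of $h$-weight $k\ge0$, it lowers the $h'$-weight from $-k$ to $-k-2$. So $f'$ lies in the dense $Z_{G_0}(e)$-orbit of the conormal space, and it is a generic covector.

The positive real Kazhdan action contracts $S_0$ to $e$ and preserves $Z_0$ and the strata. Hence $H^*_{Z_0}(S_0,IC_b)$ is the stalk of $R\Gamma_{Z_0}(IC_b|_{S_0})$ at $e$. This stalk is the normal Morse group of $IC_b$ at $(e,f')$. For a perverse sheaf and a generic covector, it lies in a single degree, independent of $b$, and has dimension $\chi_b$ [KS, Chapters IX–X]. Now apply (4). ∎

Define $\nu:X\to\mathcal N$ by translating solutions, $T\mapsto T(1+\cdot)$. This map is $\Delta$-equivariant, and
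$$\nu(x)=\beta(1)=\operatorname{Ad}(g_T(1))x.$$
The map $T\mapsto g_T(1)$ is continuous and satisfies $g_{zT}(1)=z^\sigma g_T(1)z^{-\sigma}$. Therefore $\nu^*$ and restriction to $X$ are isomorphic as functors $D_{G\times\mathbb C^\times}(\mathcal N)\to D_{S^1}(X)$. With Proposition 10, this gives an isomorphism of graded $\mathbf H$-modules
$$\mathcal A\cong H^*_{S^1}(X,\mathcal U;\nu^*K).$$

Both the pair $(X,\mathcal U)$ and the sheaf $\nu^*K$ are $\Delta$-equivariant. The projective bundle formula gives
$$\mathcal A=\mathcal A'\oplus\mathbf r\mathcal A',\qquad\mathcal A'=H^*_\Delta(X,\mathcal U;\nu^*K),$$
and $\mathcal A'$ is stable under $\mathbf H'$.

Let $\Theta$ act by $1$ on $\mathcal A'$ and by $-1$ on $\mathbf r\mathcal A'$. It has three properties: it preserves degrees, it is $\iota$-semilinear, and it is the identity modulo $\mathbf r$.

Suppose $\chi_b>0$. By Lemma 12, $\Lambda_b$ is a direct summand of $\mathcal A$. The composite
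$$\Lambda_b\hookrightarrow\mathcal A\xrightarrow{\ \Theta\ }\mathcal A\twoheadrightarrow\Lambda_b$$
has the same three properties. Multiply it by $(-1)^p$ in degree $k_b+2p$. The result commutes with $\mathbf r$, so it descends to $L_b$. There it preserves $\mathcal F$, acts on $\operatorname{gr}_p$ by $(-1)^p$, and intertwines $\theta$ by Lemma 11. By Theorem 3(b), $L_b$ is unitary. ∎

## 7. Consequences for p-adic groups

Let $\psi$ be any Arthur parameter of $\mathbf G$, and now put $G=Z_{\mathbf G^\vee}(\psi(W_F))$. This is a reductive group, possibly disconnected. The two $SL_2$ factors give commuting triples in $\mathfrak g$. With $\sigma=h+h'$, the Vogan variety is $\mathfrak g_2$, the group acting on it is $Z_G(\sigma)$, and $C_\psi$ is the orbit of $e$ [CFMMX, §5; CO, §3].

For each cuspidal support, [AMS] constructs a twisted graded Hecke algebra $\mathbb H^\circ\rtimes\mathbb C[\mathfrak R,\natural]$. Here $\mathbb H^\circ$ is the algebra for $G^\circ$, and the finite group $\mathfrak R$ acts by diagram automorphisms. Normalize $\natural$ to take values in the roots of unity, and extend $*$ so that the basis elements of $\mathbb C[\mathfrak R,\natural]$ are unitary.

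**Corollary 13.** *For any $\mathbf G$ and $\psi$, let $L$ be an irreducible module of such an algebra whose perverse sheaf has the conormal bundle of $C_\psi$ in its characteristic cycle. Then $L$ is unitary.*

*Proof.* If $G$ is connected, the algebra is the tensor product of the algebra for the derived group with the polynomial functions on the centre of $\mathfrak g$. The second factor acts by evaluation at $0$, because $\sigma\in[\mathfrak g,\mathfrak g]$. So Theorem 2 applies.

In general, by the Clifford theory of [AMS, §§3–4], $L|_{\mathbb H^\circ}$ is a direct sum of $\mathfrak R$-conjugates of a module $L_b$, where $IC_b$ is a simple summand of the sheaf of $L$ restricted to $Z_G(\sigma)^\circ$. These summands are conjugate under $Z_G(\sigma)$. So $IC_b$ satisfies the hypothesis of Theorem 2 for a conjugate of $\psi$. Hence $L|_{\mathbb H^\circ}$ has a positive invariant form. Average it over $\mathfrak R$. ∎

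**Proof of Theorem 1.** First let $\mathbf G$ be adjoint and absolutely simple. Then $\mathbf G^\vee$ is simply connected, so $G$ is connected by Steinberg's theorem.

In [Lu4], and likewise in [So2], the representation with sheaf $IC_b$ is constructed from $L_b$ in three steps.

1. One rescales $\mathbf r$ by a nonzero real number and, depending on conventions, applies the Iwahori–Matsumoto involution. These operations respect $*$.
2. One applies Lusztig's reduction theorems [Lu3] to obtain a module for an affine Hecke algebra. This preserves unitarity by [BM2] and [BC1, §2].
3. One applies the equivalence of categories given by a unipotent type. This preserves unitarity by the main theorem of [BC1], which covers the unipotent representations of simple adjoint groups.

So Corollary 13 proves the theorem in this case. Compatibility with products and restriction of scalars gives it for all adjoint groups.

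For general $\mathbf G$, twisting $\psi$ by the parameter of a unitary weakly unramified character makes it the image of an Arthur parameter $\psi'$ of $\mathbf G_{\rm ad}$. The correspondence is equivariant for such twists [So2], so we may assume $\psi$ is this image. The Vogan varieties of $\psi$ and $\psi'$ are then the same.

Let $\pi\in\Pi_\psi$. Some simple summand of $IC(\pi)$ is $IC(\pi')$ for a representation $\pi'\in\Pi_{\psi'}$. By the functoriality theorem for unipotent representations [So3], $\pi$ is a direct summand of the pullback of $\pi'$ along $\mathbf G(F)\to\mathbf G_{\rm ad}(F)$. Since $\pi'$ is unitary, so is $\pi$. ∎
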